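\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bt}{\mathbf t}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\Rep}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Avg}{\operatorname*{Avg}}
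\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[$n$-level density on $\GL(r)$]{$n$-level density of the low-lying zeros of automorphic $L$-functions on $\GL(r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $r\ge1$ and assume GRH. We consider the cusp forms on $\GL(r)$ of level $q\asymp Q$, with harmonic weights and a short average over the height. We prove that all $n$-level densities of their zeros agree with the unitary random matrix prediction when the Fourier transform of the test function is supported in $\sum|u_i|<2r+2$. This is the whole range in which the Dirichlet polynomials involved are shorter than the size of the family. For $r=1$ it is the range $4$ of Chandee and Lee, and for modular forms it is $6$. For a single level we obtain $2r$. The main tool is an asymptotic large sieve on $\GL(r)$, which we prove by counting short vectors in lattices.
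\end{abstract}

\maketitle

\section{Introduction}

Since the work of Montgomery \cite{Mo}, the zeros of $L$-functions have been expected to behave locally like the eigenvalues of a large random matrix. For unitary matrices the limiting point process is the sine process, whose $n$-level density is
\[
W^{(n)}(x_1,\dots,x_n)=\det\left(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\right)_{i,j\le n}.
\]
Rudnick and Sarnak \cite{RS} tested this prediction on the high zeros of a single $L$-function, and Katz and Sarnak \cite{KS} formulated it for the low-lying zeros in a family. The prediction concerns all test functions $f$. Over number fields it has been verified only when $\hat f$ has restricted support, and the main problem is to enlarge that support.

The size of a family sets a natural limit. Suppose that it has about $Q^A$ members, of conductor about $Q$. After a short average over the height, support in $\sum|u_i|<2\alpha$ leads to mean squares of Dirichlet polynomials of length $Q^\alpha$. Once $\alpha>A$ there are more coefficients than $L$-functions, and the coefficients cannot be orthogonal.

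For Dirichlet characters of modulus $q\asymp Q$ one has $A=2$. Chandee and Lee \cite{CL} reached the corresponding support $4$ for all $n$, following work on the pair correlation in \cite{Oz,CLLR}. They used the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS}. For holomorphic newforms with trivial character, averaged over the level, again $A=2$. Here Baluyot, Chandee and Li \cite{BCL} and Chandee, Lee and Li \cite{CLL} obtained support $4$, doubling the range of \cite{ILS}. Related one-level densities are treated in \cite{CLM,DPR,Pa}. We know of no support larger than $4$ in the literature for a family over a number field.

Families on $\GL(r)$ are much larger, but the results on their zeros \cite{ST,MT,Ja} concern the one-level density with support inside $(-1,1)$. The large sieve inequalities of Blomer \cite{Bl} and Jana \cite{Ja} stop at length comparable to the conductor, where the Kloosterman sums of $\GL(r)$ first appear. In this paper we reach the natural limit in every degree.

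Let $G=\GL_r$, let $N$ be the upper triangular unipotent subgroup, and let $\psi$ be the standard character of $\A/\Q$ and of $N(\A)$. Let $K_1(q)\subset K=G(\hat\Z)$ consist of the matrices with last row $\equiv(0,\dots,0,1)\bmod q$. Let $\mathcal F(q)$ be the set of cuspidal representations of $G(\A)$ with conductor dividing $q$ and central character trivial on $\R_{>0}$. If $r=1$ we omit the trivial character.

Fix a smooth function $F^0$ on $G(\R)$ with $F^0(zug)=\overline{\psi(u)}F^0(g)$ for $z\in\R_{>0}$ and $u\in N(\R)$. We assume that it has compact support and $L^2$-norm $1$ on $\R_{>0}N(\R)\backslash G(\R)$. The harmonic weight of $\pi\in\mathcal F(q)$ is
\[
w_q(\pi)=\frac1{[K:K_1(q)]}\sum_\phi\bigg|\int_{\R_{>0}N(\R)\backslash G(\R)}F^0(g)W_\phi(g)\,dg\bigg|^2 .
\]
Here $\phi$ runs over an orthonormal basis of the $K_1(q)$-fixed vectors in $\pi$, and $W_\phi$ is the Whittaker function of $\phi$. These are the weights in the Kuznetsov formula for $\Gamma_1(q)$. If $F^0$ is right $O(r)$-invariant, only Maass forms occur. If $r=1$ and $F^0=1_{\R_{>0}}$, each nonprincipal character modulo $q$ has weight $1/\varphi(q)$.

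By GRH we mean the Riemann hypothesis for $L(s,\sigma\times\sigma')$, where $\sigma,\sigma'$ are unitary cuspidal representations over $\Q$ of degree at most $r$. This includes the standard $L$-functions, and we assume it throughout. Write the nontrivial zeros of $L(s,\pi)$, with multiplicity, as $\frac12+i\gamma^\pi_j$. Put $\mathcal U=(\log Q)/2\pi$ and
\[
\mathcal L_q(f)=\sum_{\pi\in\mathcal F(q)}w_q(\pi)\int_\R\sum_{\substack{j_1,\dots,j_n\\ \text{distinct}}}f\big(\mathcal U(\gamma^\pi_{j_1}-t),\dots,\mathcal U(\gamma^\pi_{j_n}-t)\big)e^{-t^2}dt,
\]
and let $\mathcal D_q=\sum_\pi w_q(\pi)\int_\R e^{-t^2}dt$. Fix a nonzero smooth function $\W\ge0$ supported in $[1,2]$.

\begin{theorem}\label{thm1}
Assume GRH. Let $r,n\ge1$, and let $f$ be a Schwartz function on $\R^n$ with $\hat f$ supported in $|u_1|+\dots+|u_n|<2r+2$. Then
\[
\lim_{Q\to\infty}\frac{\sum_q\W(q/Q)\mathcal L_q(f)}{\sum_q\W(q/Q)\mathcal D_q}=\int_{\R^n}f(\boldsymbol x)W^{(n)}(\boldsymbol x)\,d\boldsymbol x .
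\]
\end{theorem}

\begin{theorem}\label{thm2}
Assume GRH. If $\hat f$ is supported in $|u_1|+\dots+|u_n|<2r$, then $\mathcal L_q(f)/\mathcal D_q$ has the same limit as $q=Q\to\infty$ through the integers.
\end{theorem}

The two families have about $Q^{r+1}$ and $Q^r$ members, so both supports are the natural limits described above. In particular, any given compact support is reached when $r$ is large. The case $r=1$ of Theorem \ref{thm1} is the theorem of \cite{CL}, except that we keep the imprimitive characters. For $r=2$ the theorems also hold for holomorphic forms of fixed weight at least $3$ on $\Gamma_1(q)$, as we show in Section \ref{sec:cor}. We do not remove the average over $t$ or the harmonic weights.

\begin{corollary}\label{cor}
Assume GRH, and give each zero $\frac12+i\gamma$ of $L(s,\pi)$, $\pi\in\mathcal F(q)$, the weight $\W(q/Q)w_q(\pi)e^{-\gamma^2}$. As $Q\to\infty$, the proportion of simple zeros is at least $1-\frac1{3(r+1)^2}-o(1)$.
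\end{corollary}

This is the constant $11/12$ of \cite{CLLR} when $r=1$, and it is $26/27$ when $r=2$.

We now describe the proof. In Section \ref{sec:setup} we reduce to mean values of products of sums over primes. We write such a mean value as an average, over lattices of rank $r$, of a sum over pairs of vectors congruent modulo $q$. Section \ref{sec:prelim} collects the automorphic input.

In Section \ref{sec:hook} we expand the products of prime sums in determinants built from ratios $L(s)/L(s')$. The functional equation allows us to cut each numerator at length about $Q$. The use of Schur functions and Giambelli's formula for such ratios comes from random matrix theory \cite{BG,BOS}, and Rodgers \cite{Ro} used a similar truncation over function fields.

Section \ref{sec:als} contains the asymptotic large sieve. It says that if the numerators are slightly shorter than $Q$, then these determinants have no off-diagonal terms, up to a power saving. The off-diagonal terms come from lattices with a vector of length about $1/Q$ or less. By taking multiples, such a lattice has $Q/R$ times as many vectors of length at most $1/R$. Poisson summation turns the latter count into mean squares over the spectra of $\GL(j)$, $j\le r$, of conductor at most $R$. We bound these by GRH, and so gain a factor $R/Q$. This replaces the complementary divisor of \cite{CIS} and the complementary level of \cite{BCL}, and no Kloosterman sums are needed. For $r=1$ the lattices with a short vector are the major arcs, as in the work of Harper and Soundararajan \cite{HS}.

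In Section \ref{sec:rmt} we show that the diagonal terms of the truncated determinants give exactly the moments of the sine process, and we treat the numerators of length close to $Q$.

\section{Initial setup for the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:setup}

We prove the two theorems together. For Theorem \ref{thm1}, $\Avg_q$ is the average with weights $\W(q/Q)$, and $\alpha_0=r+1$. For Theorem \ref{thm2}, $\Avg_q$ is evaluation at $q=Q$, and $\alpha_0=r$. We write $\ell=\log Q$ and $\phi(x)=\int\hat\phi(u)e(ux)\,du$. The number $\epsilon>0$ is arbitrarily small and $A$ is arbitrarily large. The row vector $(0,\dots,0,1)$ of length $j$ is $e_j$. Haar measures give volume $1$ to maximal compact subgroups and to $N(\Q)\backslash N(\A)$, and are compatible with the Iwasawa decomposition.

Let $\G_j$ be the set of isobaric sums $\sigma$ of unitary cuspidal representations, of total degree $j$; thus $\G_0$ is a point. Let $c(\sigma)$ be the conductor, $C(\sigma)$ the archimedean analytic conductor, and $\kappa(\sigma)$ the number of constituents of the form $|\cdot|^{i\tau}$. The last is the number of poles of $L(s,\sigma)$.

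A \emph{seed} on $\GL_j$, local or adelic, is a bounded function with $F(uh)=\overline{\psi(u)}F(h)$ for $u\in N_j$ and with compact support modulo $N_j$. Residual representations are not generic \cite{MW}. Hence the spectral decomposition gives
\begin{equation}\label{planch}
\int_{\GL_j(\Q)\backslash\GL_j(\A)}\Big|\sum_{\gamma\in N_j(\Q)\backslash\GL_j(\Q)}F(\gamma h)\Big|^2dh=\int_{\G_j}\|F\|_\sigma^2\,d\sigma,
\end{equation}
where $\|F\|_\sigma^2=\sum_\phi|\int_{N_j\backslash\GL_j}FW_\phi|^2$ and $\phi$ runs over an orthonormal basis of cusp forms or Eisenstein series. Up to constants, $d\sigma$ is counting measure on the constituents times Lebesgue measure on their twists by $|\det|^{it}$.

Choose $\upsilon\in C_c^\infty(\R)$ of $L^2$-norm $1$. Put $F_\infty(g)=F^0(g)\upsilon(\log|\det g|)$ and $\varrho(t)=\frac1{2\pi}|\int\upsilon(y)e^{ity}dy|^2$. Let $\mu_q$ be the measure $w_q(\pi)\varrho(t)\,dt$ on the representations $\pi\otimes|\det|^{it}$ with $\pi\in\mathcal F(q)$. From now on $\pi$ denotes such a twist. We write $\E=\Avg_q\int d\mu_q$, and $\|\cdot\|_p$ for the associated norms.

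\subsection{Hecke polynomials and lattices}
Let $\mathcal H$ be the ring of polynomials in variables $X_{p,i}$ that are symmetric in $X_{p,1},\dots,X_{p,r}$ for each prime $p$. It has a basis $s_\bl=\prod_ps_{\lambda_p}(X_p)$ of products of Schur polynomials. The \emph{length} of $H=\sum c_\bl s_\bl$ is the largest value of $\prod_pp^{|\lambda_p|}$ with $c_\bl\ne0$. We put $\langle H,H'\rangle=\sum c_\bl\overline{c'_\bl}$. This is the mean of $H\overline{H'}$ when the $X_p$ are the eigenvalues of independent Haar matrices in $U(r)$.

Let $H^{(q)}$ be obtained from $H$ by setting $X_p=0$ for $p\mid q$. We regard $H$ as a function of $(q,\pi)$ by evaluating $H^{(q)}$ at the Satake parameters of $\pi$.

Let $F_\lambda$ be the right $G(\Z_p)$-invariant seed supported on $Np^\lambda G(\Z_p)$ with $F_\lambda(p^\lambda)=\delta_B^{1/2}(p^\lambda)$, where $\delta_B$ is the modulus character of the Borel subgroup. Put $F_H=F_\infty\otimes\sum c_\bl\bigotimes_pF_{\lambda_p}$. For $g\in G(\A)$ let
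\[
\Lambda_g=\{v\in\Q^r:vg_{\rm fin}\in\hat\Z^r\},\qquad |v|=|vg_\infty|.
\]
This lattice has covolume $|\det g|$. The function
\[
U_H(v,g)=\sum_{\gamma\in N(\Q)\backslash G(\Q),\ e_r\gamma=v}F_H(\gamma g)
\]
vanishes unless $v\in\Lambda_g$ and $|v|\ll1$. Define
\begin{equation}\label{Bq}
\B_q(H,H')=\int_{G(\Q)\backslash G(\A)}\sum_{v-v'\in q\Lambda_g}U_H(v,g)\overline{U_{H'}(v',g)}\,dg .
\end{equation}
For a column vector $x$ let $F_{H,x}(g)=F_H(g)\overline{\psi(e_rgx)}$. Detecting the congruence with additive characters and applying \eqref{planch}, we get
\begin{equation}\label{Bspec}
\B_q(H,H)=q^{-r}\int_{\G_r}\M^*(\sigma)\,d\sigma,\qquad \M^*(\sigma)=\int_{q^{-1}\hat\Z^r}\|F_{H,x}\|_\sigma^2\,dx .
\end{equation}
Write $\B_q=\B_q^0+\B_q^1$, where $\B_q^0$ comes from the cuspidal $\sigma$ with $\kappa(\sigma)=0$. Both forms are positive semidefinite.

\begin{lemma}\label{lem:basic}
{\rm(a)} We have $\E(H\overline{H'})=\Avg_q\B_q^0(H^{(q)},H'^{(q)})$.

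{\rm(b)} The terms $v=v'$ in \eqref{Bq} contribute $\langle H,H'\rangle$.

{\rm(c)} If $H$ has length at most $X$ and $U_H(\cdot,g)\not\equiv0$, then every nonzero $v\in\Lambda_g$ has $|v|\gg1/X$. In particular, if $X\le Q^{1/2}$ and $Q$ is large, then $\B_q(H,H)=\langle H,H\rangle$ and $\E|H|^2\le\langle H,H\rangle$.
\end{lemma}

\begin{proof}
(a) For $H^{(q)}$ the vector $v$ is primitive modulo $q$. The $[K:K_1(q)]$ primitive classes are permuted by $K$, so they contribute equally. The class of $e_r$ gives the seed supported on $NK_1(q)$ at the primes dividing $q$. By Shintani's formula, its integral against a $K_1(q)$-invariant Whittaker function $W$ of $\pi$ is $[K:K_1(q)]^{-1}H^{(q)}(\pi)\int F_\infty W$. Now apply \eqref{planch}.

(b) Unfold the sum over $v$ and apply Parseval's identity along the last column. Repeating this gives $\int_{N(\A)\backslash G(\A)}F_H\overline{F_{H'}}=\langle H,H'\rangle$. The inductive step is written out in the proof of Lemma \ref{lem:short}.

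(c) After multiplying $g$ by an element of $G(\Q)$, we may assume that $F_H(g)\ne0$. Then the diagonal part of $g$ is $\asymp1$ at infinity and is $\diag(m_1,\dots,m_r)$ at the finite places, with integers $m_i\le X$. If $v_i$ is the first nonzero coordinate of $v$, then $m_iv_i\in\Z$ and $|v|\gg|v_i|$.
\end{proof}

The following lemma is proved in Section \ref{sec:spec}.

\begin{lemma}\label{lem:mass}
We have $\E1\to1$ and $\E\,C(\pi)^A\ll1$. Moreover $\ell^{-1}\log c(\pi)\to1$ in measure.
\end{lemma}

\subsection{Reduction to sums over primes}
Let $Z(\phi)=\sum_j\phi(\mathcal U\gamma_j^\pi)$ and
\[
D(g)=\frac1\ell\sum_p\sum_{m\ge1}\frac{\log p}{p^{m/2}}\,g\Big(\frac{m\log p}\ell\Big)(X_{p,1}^m+\dots+X_{p,r}^m)\in\mathcal H .
\]
For $\hat\phi\in C_c^\infty(\R)$, the explicit formula \cite{RS} gives
\begin{equation}\label{explicit}
Z(\phi)=\hat\phi(0)\frac{\log c(\pi)}\ell-D(\hat\phi)-\overline{D\big(\widehat{\overline\phi}\big)}+O\Big(\frac{\log C(\pi)}\ell\Big)+o(1).
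\end{equation}
The primes dividing $q$ are absorbed in $o(1)$ by (F1) below.

\begin{lemma}\label{lem:moments}
Let $m\ge1$. Then $\|Z(\phi)\|_{2m}\ll_m\sup(1+x^2)|\phi(x)|$. If all $\pi$ are twisted by $|\det|^{it_0}$, this holds with an extra factor $\log(2+|t_0|)$. If $\hat\phi$ is smooth and supported in $[-\eta,\eta]$ with $\eta\le1/2m$, then
\[
\|Z(\phi)-\hat\phi(0)\|_{2m}\ll_m\eta\sup|\hat\phi|+o(1).
\]
\end{lemma}

\begin{proof}
Let $g$ be supported in $[-\eta,\eta]$. In the Haar model, $D(g)$ is a sum over $p\le Q^\eta$ of independent variables of mean zero, bounded by $O(\sup|g|\,p^{-1/2}\ell^{-1}\log p)$. Lemma \ref{lem:basic}(c) for $D(g)^m$ and Hoeffding's inequality give $\|D(g)\|_{2m}\ll\eta\sup|g|$, uniformly under twisting. The last assertion now follows from \eqref{explicit} and Lemma \ref{lem:mass}.

For the others we use positivity, as in \cite{CLL}. Choose $\phi_0\ge1_{[0,1]}$ with $\hat\phi_0\in C_c^\infty(-1/2m,1/2m)$. Majorize $(1+x^2)^{-1}$ by a multiple of $\sum_{i\in\Z}(1+i^2)^{-1}\phi_0(x-i)$, and note that translating $\phi_0$ amounts to twisting $\pi$.
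\end{proof}

Let $\E_{\sin}$ denote expectation for the sine process. For $g\in C_c^\infty(0,\infty)$, the analogue of $D(g)$ for this process is $-\sum_x\int g(u)e(ux)\,du$, summed over its points. We denote it by $D(g)$ as well. Let $\mathcal P_\alpha$ be the span of the products $D(g_1)\cdots D(g_m)$ with $m\ge0$, $g_i\in C_c^\infty(0,\infty)$ and $\sum_i\max\supp g_i\le\alpha$.

\begin{proposition}\label{prop:main}
If $\alpha<\alpha_0$ and $P,P'\in\mathcal P_\alpha$, then $\E(P\overline{P'})\to\E_{\sin}(P\overline{P'})$.
\end{proposition}

\begin{proof}[Deduction of Theorems \ref{thm1} and \ref{thm2}]
We first use the weight $\varrho(t)$ in place of $e^{-t^2}$. By a partition of unity and Fourier series, $f$ is a rapidly convergent sum of products $\prod\phi_i(x_i)$ with $\supp\hat\phi_i\subset[-\eta_i,\eta_i]$ and $\sum\eta_i<2\alpha_0$. Lemma \ref{lem:moments} allows us to treat one product at a time. The combinatorial sieve of \cite{RS} expresses the sum over distinct zeros through products $\prod_I Z(\prod_{i\in I}\phi_i)$, where $I$ runs over the blocks of a set partition. This preserves the support condition. So it suffices to prove that
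\[
\E\prod_iZ(\phi_i)\to\E_{\sin}\prod_iZ(\phi_i).
\]

Split off smoothly the part of each $\hat\phi_i$ in $[-\eta,\eta]$. By Lemma \ref{lem:moments} and H\"older's inequality, we may replace its contribution by $\hat\phi_i(0)$ with an error $O(\eta)+o(1)$. The same is true for the sine process, where the moments in question are Gaussian \cite{HR}. We let $\eta\to0$ at the end. Cut the rest of $\hat\phi_i$ into pieces supported in short intervals.

By \eqref{explicit} we are left with $\E\prod D(g_i)\overline{\prod D(g'_i)}$. Let $I$ and $I'$ be the sums of the intervals supporting the $g_i$ and the $g'_i$, so that $\max I+\max I'\le\sum\eta_i$. If $I\cap I'=\emptyset$, the mean vanishes for large $Q$, because $\hat\varrho$ has compact support. It also vanishes for the sine process, by translation invariance. Otherwise both maxima are less than $\alpha_0$, since the intervals are short, and Proposition \ref{prop:main} applies.

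The weights $\varrho$ span a dense subspace of the Schwartz space. By Lemma \ref{lem:moments} with $t_0\in\Z$, the $n$-level sum formed with any weight $\varrho_1$ is $\ll\sup(1+t^2)|\varrho_1(t)|$, and so is the total mass. Hence the result extends to $e^{-t^2}$.
\end{proof}

\section{Preliminary lemmas}\label{sec:prelim}

We use four standard facts. Let $j\le r$ and $\vartheta=\frac12-\frac1{r^2+1}$. A superscript $(c)$ on an $L$-function removes the Euler factors at $p\mid c$.

\smallskip
(F1) The local components of $\sigma\in\G_j$ have exponents at most $\vartheta$ in absolute value \cite{LRS,MS}. In particular, the inverse roots $\alpha_{p,i}$ of $L_p(s,\sigma)^{-1}$ satisfy $|\alpha_{p,i}|\le p^\vartheta$.

(F2) Let $c(\sigma)\mid c$ and $\Rep s\ge\frac12+\delta$. Then $L^{(c)}(s,\sigma)^{\pm1}\ll_{\delta,\epsilon}(c\,C(\sigma)(2+|s|))^\epsilon$, where for the plus sign $s$ is at distance at least $\delta$ from the poles. Similar bounds hold for Rankin--Selberg $L$-functions and their residues. This follows from GRH by applying the Borel--Carath\'eodory and three circles theorems to the logarithm.

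(F3) Let $\sigma_p$ be generic of conductor $p^e$. It has no nonzero $K_1(p^{e'})$-fixed vector for $e'<e$, and it has a unique line of $K_1(p^e)$-fixed vectors \cite{JPSS}. On this line $W(p^\lambda)=\delta_B^{1/2}(p^\lambda)s_\lambda(\alpha_p)W(1)$ for all partitions $\lambda$, with the restriction $\lambda_j=0$ if $e\ge1$ \cite{Mi,Mat}. In that case $L_p$ has degree less than $j$, and we pad $\alpha_p$ with zeros.

(F4) On a generic unitary representation of $\GL_j$ over a local field, the norm given by $\|W\|^2=\int_{N_{j-1}\backslash\GL_{j-1}}|W|^2$ is invariant \cite{Be,Ba}. Let $\sigma\in\G_j$ have distinct constituents, let $c(\sigma)\mid c$, and let $S$ consist of $\infty$ and the primes dividing $c$. For a seed $F$ that is spherical outside $S$,
\[
\|F\|_\sigma^2=Z_S(\sigma)\sum_W\Big|\int F\cdot(W\otimes W^\circ)\Big|^2 .
\]
Here $W$ runs over an orthonormal basis of the Whittaker model of $\sigma_S$, and $W^\circ$ is spherical with $W^\circ(1)=1$. Up to a factor $e^{O(|S|)}$, the number $Z_S(\sigma)^{-1}$ is the leading coefficient of $L^{(c)}(s,\sigma\times\tilde\sigma)$ at $s=1$. For cusp forms this is due to Jacquet and Shalika \cite{JS}. For Eisenstein series one also uses that the Jacquet integral preserves these norms \cite[Appendix A]{FLO}. By (F2), $Z_S(\sigma)\ll(c\,C(\sigma))^\epsilon$, and $Z_S(\sigma)\gg(c\,C(\sigma))^{-\epsilon}$ if $\sigma$ is cuspidal.

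\smallskip
For a seed $F$ on $\GL_j(\Q_v)$ and a generic unitary $\sigma_v$, put
\[
m(F,x)=\sum_W\Big|\int_{N_j\backslash\GL_j}F(h)\overline{\psi(e_jhx)}W(h)\,dh\Big|^2\qquad(x\in\Q_v^j),
\]
where $W$ runs over an orthonormal basis.

\begin{lemma}\label{lem:parseval}
Uniformly in $v$ and $\sigma_v$,
\[
\int_{\Q_v^j}m(F,x)\,dx\ll\int_{N_j\backslash\GL_j}|F(h)|^2|\det h|^{-1}dh .
\]
If $v=\infty$ and $F$ is supported in a fixed compact set modulo $N_j$, then $m(F,0)$ satisfies the same bound.
\end{lemma}

\begin{proof}
For $u\ne0$ choose $g_u$ with last row $u$, and write $h=h'g_u$ with $h'\in N_{j-1}\backslash\GL_{j-1}$. Then $dh=|\det h|^{-1}dh'\,du$, up to a constant $\asymp1$. The integral defining $m(F,x)$ is the Fourier transform in $u$ of $\int(F|\det|^{-1})(h'g_u)W(h'g_u)\,dh'$. By (F4), the functions $W(\cdot\,g_u)$ are orthonormal. So Plancherel's theorem in $u$ and Bessel's inequality in $h'$ give the first claim. For the second, $u$ is bounded, and we use Cauchy--Schwarz instead of Plancherel.
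\end{proof}

\begin{lemma}\label{lem:capelli}
Let $v=\infty$, and let $F$ run over a bounded set of smooth seeds with common compact support modulo $N_j$. For $\sigma\in\G_j$ and $Y\ge1$,
\[
\int_{|x|\le Y}m(F,x)\,dx\ll(1+C(\sigma)/Y)^{-A},\qquad m(F,0)\ll C(\sigma)^{-A}.
\]
\end{lemma}

\begin{proof}
Let $E_{ab}$ be the elementary matrices. The Capelli determinant
\[
\Delta_s=\det\big(E_{ab}+(s+j-a)\delta_{ab}\big)
\]
is invariant under conjugation. It acts on $\sigma_\infty$ by $\prod_i(s+\mu_i)$, where $\mu$ is a fixed shift of the infinitesimal character. Comparing a polynomial of degree $j$ with its Mahler measure, we get
\begin{equation}\label{capelli}
C(\sigma)\asymp\prod_i(1+|\mu_i|)\asymp\max_{s\in\{0,\dots,j\}}\prod_i|s+\mu_i| .
\end{equation}
Integrate by parts with $\Delta_s^A$. This replaces $F$ by a polynomial in $x$ whose coefficients are seeds of the same kind. We claim that its degree is at most $A$. By rotation we may assume that only the first coordinate of $x$ is nonzero. Then $E_{ab}$ annihilates $\psi(e_jhx)$ unless $b=1$, and each monomial of $\Delta_s$ contains at most one factor $E_{a1}$. This proves the claim. Now apply Lemma \ref{lem:parseval} to $F$ and to the coefficients.
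\end{proof}

The next lemma follows the argument of Jana and Nelson \cite[Theorem 9]{JN}.

\begin{lemma}\label{lem:count}
Let $c,Y\ge1$, and consider the $\sigma\in\G_j$ with $c(\sigma)\mid c$ and $C(\sigma)\le Y$. Those with $\kappa(\sigma)=\kappa$ have measure
\[
\ll(cY)^\epsilon c^{\,j-\kappa}Y^{\max(j-\kappa,1)},
\]
and those that are not cuspidal have measure $\ll(cY)^\epsilon c^{\,j-1}Y^j$.
\end{lemma}

\begin{proof}
Conductors are multiplicative over the constituents, and the characters $|\cdot|^{i\tau}$ with $|\tau|\le Y$ have measure $\ll Y$. After a dyadic decomposition, it therefore suffices to show that the cuspidal $\sigma$ with $c(\sigma)=c$ and $C(\sigma)\le Y$ have measure $\ll(cY)^{j+\epsilon}$.

Let $\Omega_\infty$ be the set of matrices within $\tau$ of the identity whose last row is within $\tau/Y$ of $e_j$. By \cite[Theorem 7]{JN} and (F1), there are $\tau,\iota>0$, depending only on $r$, such that each $\sigma_\infty$ has a unit vector $W$ with $\Rep W\ge\iota$ on $\Omega_\infty$. Put $\Omega=\Omega_\infty\times K_1(c)$ and
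\[
F(g)=\operatorname{vol}(\Omega)^{-1}\int_{N_j(\A)}1_\Omega(ug)\psi(u)\,du .
\]
By (F1) and (F3), the newvector at $p\mid c$ has $|W(1)|\gg\|W\|$. So $\|F\|_\sigma^2\gg(cY)^{-\epsilon}$ by (F4).

Suppose that $\gamma\in\GL_j(\Q)$ lies in $N_j(\A)\Omega\Omega^{-1}N_j(\A)$. The first nonzero entry of its last row is unchanged by $N_j$ on either side, and it is an integer. If $\tau$ is small, this forces the last row to be $e_j$. By induction, $\gamma\in N_j(\Q)$. Hence the left side of \eqref{planch} equals $\int_{N_j\backslash\GL_j}|F|^2\ll\operatorname{vol}(\Omega)^{-1}\ll(cY)^j$.
\end{proof}

\begin{lemma}\label{lem:fe}
Let $\delta_0=\frac12(\frac12-\vartheta)$. For $\pi$ in the support of $\mu_q$ and $0\le\delta\le\delta_0$,
\[
|L^{(q)}(\tfrac12-\delta+i\tau,\pi)|\le\big(Q^{1+o(1)}C(\pi)(1+|\tau|)^r\big)^\delta\,|L^{(q)}(\tfrac12+\delta+i\tau,\pi)| .
\]
\end{lemma}

\begin{proof}
The completed $L$-function has the same modulus at the two points. On the segment joining them, (F1) gives $\Rep L_\infty'/L_\infty\le\frac12\log(C(\pi)(1+|\tau|)^r)+O(1)$ and $\sum_{p\mid q}|L_p'/L_p|\ll\sum_{p\mid q}p^{-\delta_0}\log p=o(\ell)$.
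\end{proof}

\section{Extracting the main contribution from the sums over primes}\label{sec:hook}

Put $\bL(z)=\prod_{p,i}(1-X_{p,i}p^{-1/2-z/\ell})^{-1}$. Let $\sE$ and $\sM$ be the $\mathcal H$-valued atomic measures on $[0,\infty)$ with
\[
\int e^{-zx}\sE(dx)=\bL(z),\qquad\int e^{-wy}\sM(dy)=\bL(w)^{-1}.
\]
Their convolution is the unit mass at $0$. Define a distribution $\sA$, supported in the quadrant $a,b\ge0$, by
\begin{equation}\label{defA}
\sA(\Phi)=\iint\Big(\int_0^x\Phi(x-t,y+t)\,dt\Big)\sE(dx)\sM(dy).
\end{equation}
Its value on $e^{-za-wb}$ is
\[
\tilde\sA(z,w)=\frac1{w-z}\Big(\frac{\bL(z)}{\bL(w)}-1\Big).
\]

Let $\CC_k(\alpha,\beta)$ be the space of smooth functions $\Phi(a_1,\dots,a_k;b_1,\dots,b_k)$ that are alternating in the $a_i$ and in the $b_i$, and are supported where
\[
a_i,b_i\ge-1,\qquad a_i\le\beta,\qquad\sum_i(a_i+b_i)\le\alpha .
\]
For $k=0$ it consists of the constants. We write $\|\Phi\|$ for a $C^B$-norm, where $B$ depends only on $r$ and the orders $k$ involved, and may change from one statement to the next. Pairing $a_i$ with $b_i$, we put
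\[
H_\Phi=\frac1{k!}\sA^{\otimes k}(\Phi)\in\mathcal H .
\]
This has length at most $Q^\alpha$. With $\tilde\Phi(z,w)=\int\Phi\,e^{z\cdot a+w\cdot b}\,da\,db$, Laplace inversion gives
\begin{equation}\label{mellin}
H_\Phi=\frac1{k!}\int\tilde\Phi\prod_i\tilde\sA(z_i,w_i)\frac{dz\,dw}{(2\pi i)^{2k}}
=\frac1{k!^2}\int\tilde\Phi\,\det\big(\tilde\sA(z_i,w_j)\big)\frac{dz\,dw}{(2\pi i)^{2k}} .
\end{equation}

We recall some identities for symmetric functions \cite[I.3--I.4]{Mac}. Let $h(x)=\exp(\sum_mp_mx^m/m)$ be the generating series of the complete symmetric functions, and put
\begin{equation}\label{hook}
\frac1{x-y}\Big(\frac{h(x)}{h(y)}-1\Big)=\sum_{a,b\ge0}S_{a,b}x^ay^b .
\end{equation}
Then $S_{a,b}=\sum_{t=0}^bh_{a+1+t}h^*_{b-t}$, where $h_m$ and $h^*_m$ are the coefficients of $h$ and $1/h$. If $\lambda$ has Frobenius coordinates $(a_1,\dots,a_k\,|\,b_1,\dots,b_k)$, Giambelli's formula reads $s_\lambda=(-1)^{\sum b_i}\det(S_{a_i,b_j})$. For two specializations $X$ and $Y$, Cauchy's identity therefore becomes
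\begin{equation}\label{cauchy}
\exp\sum_m\frac{p_m(X)p_m(Y)}m=\sum_\lambda s_\lambda(X)s_\lambda(Y)=\sum_k\frac1{k!}\sum_{a_i,b_i\ge0}\prod_iS_{a_i,b_i}(X)\,\det\big(S_{a_i,b_j}(Y)\big).
\end{equation}

Let $P=D(g_1)\cdots D(g_m)\in\mathcal P_\alpha$. Take commuting variables $\nu_i$ with $\nu_i^2=0$, and put
\[
g=\sum_i\nu_ig_i,\qquad g^\pm=\sum_{j\ge1}\frac{(\pm g)^{*j}}{j!},\qquad \mathcal K(a,b)=g^+(a+b)+\int_0^\infty g^+(a+t)g^-(b-t)\,dt .
\]
Take the coefficient of $\nu_1\cdots\nu_m$ in $\det(\mathcal K(a_i,b_j))_{i,j\le k}$. Multiply it in each variable by a fixed smooth function that equals $1$ on $[0,\infty)$ and $0$ on $(-\infty,-1]$. The result $\Phi_k$ lies in $\CC_k(\alpha,\infty)$, does not depend on $Q$, and vanishes for $k>m$. For a linear combination of products we define $\Phi_k$ by linearity.

\begin{lemma}\label{lem:expand}
We have $P=\sum_kH_{\Phi_k}$ in $\mathcal H$.
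\end{lemma}

\begin{proof}
Let $M$ be a large integer, and define $Y$ by $p_m(Y)=(m/M)g(m/M)$. Comparing sums with integrals, we find that
\begin{equation}\label{SY}
M\,S_{a,b}(Y)=\mathcal K(a/M,b/M)+O(1/M),
\end{equation}
and $S_{a,b}(Y)=0$ for $a+b>\alpha M$. Define $X$ by
\[
h(x)=\prod_{p,i}\big(1-X_{p,i}p^{-1/2}x^{\lceil M(\log p)/\ell\rceil}\big)^{-1}.
\]
Take the coefficient of $\nu_1\cdots\nu_m$ in \eqref{cauchy}, and let $M\to\infty$ with $Q$ fixed. Only finitely many prime powers occur. The left side tends to $P$. On the right side, the sum over $t$ in $S_{a,b}(X)$ is a Riemann sum for the integral in \eqref{defA}.
\end{proof}

Next we compute the diagonal terms.

\begin{lemma}\label{lem:diag}
For $\Phi\in\CC_k(\alpha,\infty)$ and $\Phi'\in\CC_{k'}(\alpha,\infty)$, uniformly for $q\le2Q$,
\[
\langle H_\Phi^{(q)},H_{\Phi'}^{(q)}\rangle=\frac{1_{k=k'}}{k!^2}\int_{[0,\infty)^{2k}}\Phi\overline{\Phi'}+o(1)\|\Phi\|\|\Phi'\| .
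\]
\end{lemma}

\begin{proof}
We use \eqref{mellin} on the lines $\Rep z_i=1$ and $\Rep w_i=2$, where all the series have square summable coefficients. After expanding the determinants, we need the inner product of two products $\prod_i\bL(z_i)/\bL(w_i)$ and $\prod_j\bL(z'_j)/\bL(w'_j)$. Let $T\ge2$ bound all the variables. The inner product is an Euler product over $p\nmid q$. Terms of different degrees are orthogonal, so the factor at $p$ is
\[
1+\frac1p\sum_i(p^{-z_i/\ell}-p^{-w_i/\ell})\overline{\sum_j(p^{-z'_j/\ell}-p^{-w'_j/\ell})}+O\Big(\frac1{p^2}\min\Big(1,\frac{T\log p}\ell\Big)^2\Big).
\]
The middle term is $\ll p^{-1-2/\ell}\min(1,T\ell^{-1}\log p)^2$. Hence the product is $\ll T^{O(1)}$. By the prime number theorem and Frullani's integral, it tends to
\[
\prod_{i,j}\frac{(z_i+\overline{w'_j})(w_i+\overline{z'_j})}{(z_i+\overline{z'_j})(w_i+\overline{w'_j})},
\]
locally uniformly in the variables and uniformly in $q$.

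By Cauchy's identity, this is also the limit as $M\to\infty$ of the Hall inner product of $\prod h(e^{-z_i/M})/h(e^{-w_i/M})$ with the corresponding primed product. The $s_\lambda$ are orthonormal for the Hall inner product. So \eqref{hook}, Giambelli's formula and the Cauchy--Binet formula show that the inner product of the two determinants in \eqref{mellin} tends to
\[
1_{k=k'}\det\Big(\frac1{z_i+\overline{z'_j}}\Big)\det\Big(\frac1{w_i+\overline{w'_j}}\Big).
\]
We conclude by dominated convergence, writing $1/(z+\overline{z'})=\int_0^\infty e^{-(z+\overline{z'})a}da$.
\end{proof}

On the family, only the region $a_i\le1$ matters.

\begin{lemma}\label{lem:long}
Fix $\eta>0$. Let $V$ be a smooth function of $(x_i,y_i)_{i\le k}$, supported in a fixed compact set, that vanishes when all $x_i\le1+\eta$. Then $\|(\sE\otimes\sM)^{\otimes k}(V)\|_2=o(1)\|V\|$. In particular, $\|H_\Phi\|_2\to0$ if $\Phi$ vanishes when all $a_i\le1+\eta$.
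\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $V$ is supported in $x_1\ge1+\eta/2$. The quantity to be bounded is a multiple of $\int\tilde V\prod\bL(z_i)/\bL(w_i)$. Since $L(s,\pi)$ is entire, we may move $z_1$ to real part $-\delta_0\ell$. Move the other variables to real part $\epsilon\ell$. Lemma \ref{lem:fe} and (F2) give the bound $Q^{-\delta_0\eta/2+O(\epsilon)}C(\pi)\|V\|$, and we apply Lemma \ref{lem:mass}.
\end{proof}

\section{The asymptotic large sieve on $\GL(r)$}\label{sec:als}

\begin{proposition}\label{prop:als}
Let $\alpha<\alpha_0$ and $\beta<1$. There are $\eta_0,\delta>0$ such that for all $\Phi\in\CC_k(\alpha,\beta)$ and $\Phi'\in\CC_{k'}(\alpha,1+\eta_0)$,
\[
\E(H_\Phi\overline{H_{\Phi'}})=\Avg_q\,\langle H_\Phi^{(q)},H_{\Phi'}^{(q)}\rangle+O(Q^{-\delta}\|\Phi\|\|\Phi'\|).
\]
\end{proposition}

In Section \ref{sec:spec} we bound $H_\Phi$ on the whole generic spectrum. In Section \ref{sec:short} we deduce a bound for the mean number of short vectors, and in Section \ref{sec:concl} we apply it to the off-diagonal terms.

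We assume throughout that $\|\Phi\|,\|\Phi'\|\le1$. For squarefree $d$, let $H_{\Phi,d}$ be the part of $H_\Phi$ with $\lambda_p\ne0$ for all $p\mid d$. Inclusion--exclusion and the divisor bound give
\begin{equation}\label{Hd}
H_\Phi^{(q)}=\sum_{d\mid q}\mu(d)H_{\Phi,d},\qquad\langle H_{\Phi,d},H_{\Phi,d}\rangle\ll Q^\epsilon/d .
\end{equation}
In the next two subsections $H=H_{\Phi,d}$, where $d\le2Q$ and $\Phi\in\CC_k(\alpha,\beta)$, and we allow any $\beta\in[0,2]$.

\subsection{A bound on the spectrum}\label{sec:spec}
Let $0\le j\le r$, let $\bt=\diag(t_{j+1},\dots,t_r)$ have idelic entries, and let $\omega\in O(r)$. We put $t_{r+1}=1$. Let $\delta_j$ be the modulus character of the standard parabolic subgroup with Levi factor $\GL_j\times\GL_1^{r-j}$. For $x\in\A^j$ define seeds on $\GL_j(\A)$ by
\[
F_j(h)=\delta_j^{-1/2}(\diag(h,\bt))F_H(\diag(h,\bt)\omega),\qquad F_{j,x}(h)=F_j(h)\overline{\psi(e_jhx)} .
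\]
They vanish unless $t_i\asymp1$ at infinity and, at each prime, the $t_i$ are integral and divide $t_{j+1}$. For an integer $c\ge1$ and $Y\ge1$, put
\[
\M_j(\sigma;c,Y)=\iiint\|F_{j,x}\|_\sigma^2\,dx\,\frac{d\bt}{|\det\bt|}\,d\omega .
\]
The integral is over the region where $|x_\infty|\le Y$, and $cx$ and $c/t_{j+1}$ are integral at every prime.

\begin{lemma}\label{lem:spec}
Let $c,Y\ll Q$. Then $\M_j(\sigma;c,Y)=0$ unless $c(\sigma)\mid c$, and for almost all $\sigma\in\G_j$,
\[
\M_j(\sigma;c,Y)\ll Q^{\beta\kappa(\sigma)+\epsilon}(1+C(\sigma)/Y)^{-A}.
\]
The quantity $\M^*(\sigma)$ in \eqref{Bspec} vanishes unless $c(\sigma)\mid q$. If $d\mid q$, then for almost all $\sigma$,
\[
\M^*(\sigma)\ll Q^{\beta\kappa(\sigma)+\epsilon}C(\sigma)^{-A}\Big(\frac d{(d,q/c(\sigma))}\Big)^{2\vartheta-1}.
\]
\end{lemma}

\begin{proof}
On the support of $F_j$, the vector $e_jh$ is integral at every prime. So $F_{j,x}$ is right invariant under the stabilizer in $\GL_j(\hat\Z)$ of $x$ modulo $\hat\Z^j$. This group contains a conjugate of the transpose of $K_1(c)$. Since $\sigma$ and $\tilde\sigma$ have the same conductor, (F3) gives the vanishing.

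By (F4), $\M_j$ is the product of $Z_S(\sigma)$, an archimedean factor, and $\|\Xi(H)\|^2$. Here $\Xi=\bigotimes_p\Xi_p$ is a linear map from $\mathcal H$ to a Hilbert space. The archimedean factor is bounded by Lemma \ref{lem:capelli}. For $p\nmid c$, the $t_i$ are units and $x$ is integral at $p$. So by (F3), $\Xi_p$ is evaluation at the Satake parameters of $\sigma_p$, padded with $r-j$ zeros. For $p\mid c$, Lemma \ref{lem:parseval} and the Iwasawa decomposition give
\[
\Big\|\Xi_p\Big(\sum c_\lambda s_\lambda\Big)\Big\|^2\ll\sum|c_\lambda|^2p^{|\lambda|}.
\]
For the Euler factor of $\prod\bL(z_i)/\bL(w_i)$, the right side is
\[
\int_{U(r)}\prod_i\bigg|\frac{\det(1-p^{-w_i/\ell}U)}{\det(1-p^{-z_i/\ell}U)}\bigg|^2dU .
\]
This is $O_\delta(1)$ when all real parts are at least $\delta\ell$. In that region it follows that
\[
\Xi\bigg(\Big(\prod_i\frac{\bL(z_i)}{\bL(w_i)}\Big)_d\bigg)=\prod_i\frac{L^{(cd)}(\frac12+z_i/\ell,\sigma)}{L^{(cd)}(\frac12+w_i/\ell,\sigma)}\cdot\Xi'(z,w),
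\]
where $\Xi'$ is holomorphic and has norm $\ll(cd)^\epsilon$.

Insert this into the first integral in \eqref{mellin}, starting with lines far to the right. By GRH we may move each $w_i$ to real part $2\delta\ell$. There is no pole at $z_i=w_i$. In each $z_i$ there are at most $\kappa(\sigma)$ poles, with real part $\ell/2$, and for almost all $\sigma$ they are simple. Let $\Gamma$ be the boundary of the union of the discs of radius $\delta\ell$ around them. Replace each $z_i$-contour by $\Gamma$ together with the line $\Rep z_i=\delta\ell$.

Consider a term in which more than $\kappa(\sigma)$ variables lie on $\Gamma$. In each of its residues two of the $z_i$ coincide, and there $\tilde\Phi=0$ because $\Phi$ is alternating. So these terms vanish. In the other terms, the condition $a_i\le\beta$ gives
\[
\tilde\Phi\ll Q^{\beta\kappa(\sigma)/2+O(\delta)}(1+|z|+|w|)^{-B}.
\]
Taking $\delta$ small and using (F2), we get $\|\Xi(H)\|\ll Q^{\beta\kappa(\sigma)/2+\epsilon}C(\sigma)^\epsilon$. This proves the first bound.

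The same argument applies to $\M^*$, with $j=r$ and $c=q$. It remains to gain the last factor. Let $p\mid d$, and suppose that $p^e$ exactly divides both $q$ and $c(\sigma)$. The integral over $x_p$ splits the seed according to the class of $e_rg$ modulo $p^e$. An imprimitive class is fixed by a conjugate of $K_1(p^{e-1})$, so it contributes nothing. For the primitive classes, (F3) shows that $\Xi_p(s_\lambda)=s_\lambda(\alpha_p)\Xi_p(1)$. Since $p\mid d$, the constant term of the Euler factor has been removed. So the factor at $p$ has norm $\ll p^{\vartheta-1/2}$.
\end{proof}

Combining this with \eqref{Bspec} and Lemma \ref{lem:count}, we obtain for $d\mid q$ that
\begin{align}
\B_q^0(H,H)&\ll Q^\epsilon\sum_{c\mid q}\Big(\frac cq\Big)^r\Big(\frac d{(d,q/c)}\Big)^{2\vartheta-1}\ll Q^{2\epsilon}d^{2\vartheta-1},\label{B0}\\
\B_q^1(H,H)&\ll Q^\epsilon\big(Q^{\beta-1}+Q^{r(\beta-1)}\big).\label{B1}
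\end{align}

\begin{proof}[Proof of Lemma \ref{lem:mass}]
Take $H=1$ and $\beta=0$. We have $\B_q(1,1)=1$ by Lemma \ref{lem:basic}(c), so \eqref{B1} gives $\E1\to1$. The terms $c\le Q^{1-\eta}$ in \eqref{B0} show that $c(\pi)>Q^{1-\eta}$ outside a set of measure $o(1)$. Finally, replacing $F_\infty$ by its image under the transpose of $\Delta_s^A$ multiplies $\mu_q$ by $\prod|s+\mu_i|^{2A}$. The total mass stays bounded, by Lemma \ref{lem:basic} for the new seed. Now use \eqref{capelli}.
\end{proof}

\subsection{Counting short vectors}\label{sec:short}
For a column vector $y\in\Q^r\backslash\A^r$, let
\[
\Theta_H(g,y)=\sum_vU_H(v,g)\overline{\psi(vy)} .
\]
Define $\theta:\Lambda_g\to\R/\Z$ by $e(\theta(w))=\psi(wy)$. In the setting of Theorem \ref{thm1} put
\[
\N_R(g,y)=\#\{w\in\Lambda_g\setminus\{0\}:|w|\le1/R,\ \|\theta(w)\|_{\R/\Z}\le1/R\}.
\]
In the setting of Theorem \ref{thm2} we omit the condition on $\theta$.

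\begin{lemma}\label{lem:short}
For $1\le R\le Q$,
\[
\iint|\Theta_H|^2\N_R\,dy\,dg\ll Q^\epsilon\Big(\frac{Q^\alpha}{R^{\alpha_0}}+\Big(1+\frac{Q^\beta}R\Big)^r\Big).
\]
\end{lemma}

\begin{proof}
We unfold one column at a time, as in the Rankin--Selberg method; compare \cite{JS} and \cite[\S19]{Ne}. In any dimension, let $\Psi$ be the indicator function of the adelic vectors that are integral at all primes and have length at most $R$ at infinity. Put
\[
\Theta_j(h,y)=\sum_{\gamma\in N_j(\Q)\backslash\GL_j(\Q)}F_j(\gamma h)\overline{\psi(e_j\gamma y)},
\]
and consider
\begin{equation}\label{IJ}
\int\frac{|\Theta_j(h,y)|^2}{|\det h\det\bt|}\sum_{\xi\in\Q^j}\sum_{c\in\Q}\Psi\big(h^{-1}(\xi-cy),\,c/t_{j+1}\big)\,dy\,dh\,d\bt\,d\omega .
\end{equation}
Here $y\in\Q^j\backslash\A^j$ and $h\in\GL_j(\Q)\backslash\GL_j(\A)$. Let $I_j$ be the part with $c=0$, and let $J_j$ be the rest.

The matrix $\left(\begin{smallmatrix}g&y\\0&1\end{smallmatrix}\right)$ defines a lattice of rank $r+1$ and covolume $|\det g|$. In the setting of Theorem \ref{thm1}, $\N_R$ is at most the number of its vectors of length at most $2/R$. Majorize the ball of radius $2$ by a nonnegative Schwartz function whose Fourier transform is supported in the unit ball, and apply Poisson summation. This bounds the integral in the lemma by $O(R^{-r-1}(I_r+J_r))$. In the setting of Theorem \ref{thm2}, the same argument for $\Lambda_g$ gives $O(R^{-r}I_r)$.

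We claim that $I_{j+1}=I_j+J_j$ for $j<r$. In $I_{j+1}$ the sum over $\xi$ does not depend on $y$, so we may apply Parseval's identity in $y$. This gives a sum over nonzero $v\in\Q^{j+1}$. It unfolds the domain of integration to $P(\Q)\backslash\GL_{j+1}(\A)$, where $P$ is the stabilizer of $e_{j+1}$. It also replaces $\Theta_{j+1}$ by the sum of $F_{j+1}(\gamma g)$ over $\gamma\in N_{j+1}(\Q)\backslash P(\Q)$. Now write
\[
g=\begin{pmatrix}1&y\\0&1\end{pmatrix}\diag(h,t_{j+1})\,\omega',
\]
with $\omega'$ in the maximal compact subgroup. The last sum equals $(\delta_j/\delta_{j+1})^{1/2}\Theta_j(h,y)$, where $\omega'$ is absorbed into $\omega$. The Haar measure carries the factor $\delta_{j+1}/\delta_j$. Finally, $\Psi(g^{-1}(\xi,c))$ is the summand in \eqref{IJ}. This proves the claim.

In both settings, the integral in the lemma is therefore
\begin{equation}\label{total}
\ll R^{-\alpha_0}\Big(I_0+\sum_{0\le j<\alpha_0}J_j\Big).
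\end{equation}
By \eqref{Hd}, we have $I_0=\int_{N(\A)\backslash G(\A)}|F_H|^2|\det|^{-1}\ll Q^{\alpha+\epsilon}$.

In $J_j$, the supports of $F_j$ and $\Psi$ force $c\in\Z$ and $|c|\ll R$. The sum over $\xi$ unfolds the integral over $y$ to $\A^j$. Substitute $y=hx$, which cancels the factor $|\det h|^{-1}$. The function $\Theta_j(h,hx)$ is the Poincar\'e series of the seed $F_{j,x}$. So \eqref{planch} gives
\[
J_j\ll\sum_{1\le c\ll R}\int_{\G_j}\M_j(\sigma;c,1+R/c)\,d\sigma .
\]
By Lemmas \ref{lem:spec} and \ref{lem:count}, this is
\[
\ll\sum_{\kappa\le j}Q^{\beta\kappa+\epsilon}\sum_{c\ll R}c^{\,j-\kappa}(R/c)^{\max(j-\kappa,1)}\ll Q^{2\epsilon}R^{j+1}(1+Q^\beta/R)^j .
\]
Inserting this into \eqref{total} proves the lemma.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:als}}\label{sec:concl}
By increasing $\beta$, we may assume that $\max(\frac12,\alpha/\alpha_0)\le\beta<1$. Put $\eta_0=(1-\beta)/(100r)$.

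We start from Lemma \ref{lem:basic}(a) and insert \eqref{Hd} for $\Phi$ and $\Phi'$, with divisors $d$ and $d'$ of $q$. By \eqref{B0} and Cauchy--Schwarz, the terms with $\max(d,d')>Q^{\eta_0}$ contribute $O(Q^{\epsilon-\eta_0(1/2-\vartheta)})$. By \eqref{Hd}, the same is true in $\langle H_\Phi^{(q)},H_{\Phi'}^{(q)}\rangle$.

Now let $d,d'\le Q^{\eta_0}$, and put $H=H_{\Phi,d}$, $H'=H_{\Phi',d'}$ and $m=[d,d']$. By \eqref{B1},
\[
\B_q^1(H,H')\ll Q^{\epsilon+(\beta-1+r\eta_0)/2}.
\]
So we may replace $\B_q^0$ by $\B_q$. It remains to bound
\[
\mathcal O=\Avg_q\,1_{m\mid q}\big(\B_q(H,H')-\langle H,H'\rangle\big).
\]
In \eqref{Bq} write $v-v'=qw$, where $|w|\ll1/Q$. By Lemma \ref{lem:basic}(b) and Parseval's identity,
\[
\mathcal O=\iint\Theta_H\overline{\Theta_{H'}}\sum_{\substack{w\in\Lambda_g\\0<|w|\ll1/Q}}\Avg_q\big(1_{m\mid q}\,e(q\theta(w))\big)\,dy\,dg .
\]

Put $R_1=Q^{1-3\eta_0}$. Then $|mw|\le1/R_1$ for large $Q$. In the setting of Theorem \ref{thm1}, Poisson summation shows that the average over $q$ is $O(Q^{-A})$ unless $\|\theta(mw)\|_{\R/\Z}\le1/R_1$. There are only $Q^{O(1)}$ vectors $w$, by Lemma \ref{lem:basic}(c). Hence, in both settings,
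\begin{equation}\label{CS}
\mathcal O\ll\Big(\iint|\Theta_H|^2\N_{R_1}\Big)^{1/2}\Big(\iint|\Theta_{H'}|^2\N_{R_1}\Big)^{1/2}+Q^{-A}.
\end{equation}
Lemma \ref{lem:short} bounds the second integral by $Q^{\epsilon+4r\eta_0}$.

The saving comes from the first integral. Let $R=Q^\beta$ and $T=\lfloor R_1/R\rfloor$. Let $S$ consist of $0$ and the vectors counted by $\N_{R_1}$. Every nonzero element of the $T$-fold sumset $S+\dots+S$ is counted by $\N_R$. In a torsion-free abelian group, this sumset has at least $T(|S|-1)+1$ elements. Therefore
\[
\N_{R_1}\le\N_R/T .
\]
By Lemma \ref{lem:short}, the first integral in \eqref{CS} is $\ll Q^\epsilon/T\ll Q^{\epsilon+\beta-1+3\eta_0}$. After summing over $d$ and $d'$, the off-diagonal terms contribute
\[
\ll Q^{\epsilon+2\eta_0+(\beta-1+3\eta_0+4r\eta_0)/2}\ll Q^{-(1-\beta)/3}.
\]
This proves Proposition \ref{prop:als}. \qed

\section{Comparison with random matrix theory}\label{sec:rmt}

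We first compute the moments of the sine process in the coordinates of Section \ref{sec:hook}.

\begin{lemma}\label{lem:sine}
For $P\in\mathcal P_\alpha$,
\[
\E_{\sin}|P|^2=\sum_k\frac1{k!^2}\int_{a\in[0,1]^k}\int_{b\in[0,\infty)^k}|\Phi_k|^2\,db\,da .
\]
\end{lemma}

\begin{proof}
In \eqref{cauchy} take $Y$ as in Lemma \ref{lem:expand}. Define $X$ by $h(x)=\det(1-xU)$, where $U$ is a Haar matrix in $U(M)$. The exponent on the left side is $-M^{-1}\sum_mg(m/M)\operatorname{tr}U^m$. By Poisson summation it is a linear statistic of the rescaled eigenangles, and its joint moments tend to those of $D(g)$ for the sine process.

We have $s_\lambda(X)=\pm s_{\lambda'}(U)$, where $\lambda'$ is the conjugate partition. These functions vanish if $\lambda_1>M$, and the others are orthonormal. In Frobenius coordinates, $\lambda_1\le M$ means that all $a_i<M$. Now apply Giambelli's formula and \eqref{SY} to $s_\lambda(Y)$, and let $M\to\infty$.
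\end{proof}

This is the diagonal of Lemma \ref{lem:diag}, restricted to $a_i\le1$. Proposition \ref{prop:als} covers the region $a_i<1$, and Lemma \ref{lem:long} covers the region where some $a_i>1$. We must show that nothing is concentrated at $a_i=1$.

\subsection{Numerators of length close to $Q$}
Fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\chi_\eta(a)=\chi((a-1)/\eta)$. Let $\|\cdot\|'$ be the $L^2$-norm restricted to the set $C(\pi)\le\ell$. The complement of this set has measure $o(1)$. Below, $o(1)$ refers to $Q\to\infty$ with $\eta$ fixed.

\begin{lemma}\label{lem:edge}
Let $\alpha<\alpha_0$ and $\Phi\in\CC_1(\alpha,\infty)$. For all small $\eta>0$,
\[
\|\sA((1-\chi_\eta)\Phi)\|'\ll(\eta^{1/2}+o(1))\|\Phi\| .
\]
\end{lemma}

\begin{proof}
By \eqref{defA}, $\sA((1-\chi_\eta)\Phi)=(\sE\otimes\sM)(V)$, where $V$ is supported in $x\ge1-2\eta$ and $x+y\le\alpha$. We may cut $V$ off smoothly to $y\ge-1$. By Lemma \ref{lem:long}, we may also multiply it by $\chi_\eta(x-3\eta)$. Then $V=\eta V_0((x-1)/\eta,y)$, where $V_0$ has bounded support and derivatives $O(\|\Phi\|)$. Expand $V_0$ in a Fourier series in its first variable. It now suffices to prove that
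\begin{equation}\label{edge}
\big\|\sE\big(\theta_1((x-1)/\eta)\big)\,\sM(\theta_2)\big\|'\ll\eta^{-1/2}+o(1)
\end{equation}
for $\theta_1$ supported in $[-3,3]$ and $\theta_2$ supported in $[-1,\alpha-1+2\eta]$, with $\|\theta_1\|,\|\theta_2\|\le1$.

Put $\rho=1/\eta$. For a large constant $B_1$ depending only on $r$, let
\[
\mathcal Y=\sup_{\tau\in\R}\,(1+\eta|\tau|)^{-B_1}\|\bL(\rho+i\tau)\sM(\theta_2)\|' .
\]
For $C(\pi)\le\ell$ and large $Q$, Lemma \ref{lem:fe} gives
\begin{equation}\label{reflect}
|\bL(-\rho+i\tau)|\le2e^\rho(1+|\tau|)^{r\rho/\ell}|\bL(\rho+i\tau)| .
\end{equation}
The first factor in \eqref{edge} equals $\frac1{2\pi i}\int_{(-\rho)}\eta e^z\tilde\theta_1(\eta z)\bL(z)\,dz$. For large $Q$ we have $(1+|\tau|)^{r\rho/\ell}\le2(1+\eta|\tau|)$. So the left side of \eqref{edge} is $\ll\mathcal Y$.

We bound $\mathcal Y$ in terms of itself. By the convexity bound, $\mathcal Y$ is finite, and the range $|\tau|>Q^{1/6r}$ contributes $o(1)$ if $B_1$ is large. Let $\chi^*$ be smooth, equal to $1$ on $(-\infty,\frac23]$ and to $0$ on $[\frac34,\infty)$. Put $G(s)=-\int(\chi^*)'(x)e^{sx}dx$. For $z=\rho+i\tau$, a contour shift gives
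\[
\bL(z)=\sE(e^{-zx}\chi^*(x))-\frac1{2\pi i}\int_{(-2\rho)}\bL(z+s)G(s)\frac{ds}s .
\]
On this line $G(s)\ll e^{-4\rho/3}|s|^{-A}$. For $|\tau|\le Q^{1/6r}$ we have $(1+|\tau|)^{r\rho/\ell}\ll e^{\rho/6}$. So by \eqref{reflect} the integral contributes $O(e^{-\rho/6}\mathcal Y)$ to $\mathcal Y$. This is at most $\mathcal Y/2$ when $\eta$ is small.

For the first term, let $V_1(x,y)=e^{-zx}\chi^*(x)\theta_2(y)$, cut off smoothly to $x\ge-1$. Since $\sE*\sM$ is the unit mass at $0$, definition \eqref{defA} gives
\[
(\sE\otimes\sM)(V_1)=V_1(0,0)+\sA\big((\partial_x-\partial_y)V_1\big).
\]
The function $(\partial_x-\partial_y)V_1$ lies in $\CC_1(\alpha,\frac34)$. Its $L^2$-norm on the quadrant is $\ll|z|\rho^{-1/2}\ll\eta^{-1/2}(1+\eta|\tau|)$, and its $C^B$-norm is $\ll_\eta(1+|\tau|)^{B_1}$. By Proposition \ref{prop:als} and Lemma \ref{lem:diag}, this term contributes $O(\eta^{-1/2})+o(1)$ to $\mathcal Y$. This proves \eqref{edge}.
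\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:main}}
By polarization, it suffices to show that $\|P\|_2^2\to\mathcal V$, where $\mathcal V=\E_{\sin}|P|^2$. Let $P_\eta$ be obtained from the expansion in Lemma \ref{lem:expand} by multiplying each $\Phi_k$ by $\prod_i\chi_\eta(a_i)$. The new functions lie in $\CC_k(\alpha,1-\eta)$.

Let $\eta_0$ be given by Proposition \ref{prop:als} for $\beta=1-\eta$. By Lemma \ref{lem:long}, cutting each $\Phi_k$ off smoothly between $a_i=1+\eta_0/2$ and $a_i=1+\eta_0$ changes $P$ by $o(1)$ in $L^2$. So Proposition \ref{prop:als} and Lemma \ref{lem:diag} evaluate both $\E|P_\eta|^2$ and $\E(P_\eta\overline P)$. With Lemma \ref{lem:sine}, they give
\begin{equation}\label{limits}
\lim_{\eta\to0}\lim_{Q\to\infty}\E|P_\eta|^2=\lim_{\eta\to0}\lim_{Q\to\infty}\E(P_\eta\overline P)=\mathcal V .
\end{equation}
By Cauchy--Schwarz, $\liminf\|P\|_2^2\ge\mathcal V$.

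For the upper bound, fix $\alpha'\in(\alpha,\alpha_0)$. By Fourier series, $\Phi_k$ agrees on $[0,\infty)^{2k}$ with a rapidly convergent sum of products $\prod_i\Phi^{(i)}(a_i,b_i)$, where $\Phi^{(i)}\in\CC_1(\alpha',\infty)$. Such a product contributes a multiple of
\[
\prod_i\sA(\Phi^{(i)})-\prod_i\sA(\chi_\eta\Phi^{(i)})
\]
to $P-P_\eta$. Proposition \ref{prop:als} and Lemma \ref{lem:diag} give $\|\sA(\chi_\eta\Phi^{(i)})\|_2\ll(1+o(1))\|\Phi^{(i)}\|$. Let $m\ge1$ bound the orders $k$ that occur. Lemma \ref{lem:edge}, H\"older's inequality and the subadditivity of $x^{1/m}$ then give
\[
\E\big(1_{C(\pi)\le\ell}\,|P-P_\eta|^{1/m}\big)\ll\eta^{1/2m}+o(1).
\]
So the set where $|P-P_\eta|>\eta^{1/4}$ has measure $O(\eta^{1/4m})+o(1)$. By \eqref{explicit} and Lemma \ref{lem:moments}, $\|P\|_4\ll1$. Therefore
\[
\|P\|_2\le\|P_\eta\|_2+O(\eta^{1/16m})+o(1).
\]
Now \eqref{limits} gives $\limsup\|P\|_2^2\le\mathcal V$. This proves Proposition \ref{prop:main}, and with it Theorems \ref{thm1} and \ref{thm2}. \qed

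\subsection{Simple zeros and holomorphic forms}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor}]
We follow Montgomery \cite{Mo}. Let $\phi\ge0$ be a Schwartz function with $\phi(0)=1$ and $\supp\hat\phi\subset(-r-1,r+1)$. Let $\phi_0\ge0$ be a Schwartz function of integral $1$ whose Fourier transform has small support. Apply Theorem \ref{thm1} to $\phi_0(x_1)$ and to $\phi_0(x_1)\phi(x_1-x_2)$. Note that
\[
\mathcal U\int\phi_0(\mathcal U(\gamma-t))e^{-t^2}dt=e^{-\gamma^2}+O\big(\ell^{-1}(1+\gamma^2)^{-1}\big).
\]
Every zero that is not simple has a partner at distance $0$. So the proportion of such zeros is at most
\[
\int\phi(x)\Big(1-\Big(\frac{\sin\pi x}{\pi x}\Big)^2\Big)dx+o(1).
\]
As $\phi$ approaches $\big(\frac{\sin\pi(r+1)x}{\pi(r+1)x}\big)^2$, the integral tends to $1/(3(r+1)^2)$.
\end{proof}

Finally, let $r=2$ and fix a weight at least $3$. Let $F^{\rm hol}$ be the conjugate of the lowest weight Whittaker function of the corresponding discrete series, scaled to have norm $1$. Using it in place of $F^0$ gives the classical harmonic weights for $\Gamma_1(q)$. Their total mass tends to $1$, by Petersson's formula.

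Choose a compactly supported $F^0$ within $\eta$ of $F^{\rm hol}$ in $L^2$. On forms of the given weight, the new weights are a constant $1+O(\eta)$ times the classical ones. Their total mass also tends to $1$, so all other forms have mass $O(\eta)+o(1)$. As $Q\to\infty$, the bounds in Lemma \ref{lem:moments} do not depend on $F^0$. By Cauchy--Schwarz, the two $n$-level densities differ by $O(\eta^{1/2})+o(1)$. Letting $\eta\to0$ gives Theorems \ref{thm1} and \ref{thm2}, with supports $6$ and $4$, for holomorphic cusp forms of fixed weight on $\Gamma_1(q)$.

\end{document}
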